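\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{On closures of geodesic planes in regular covers of closed hyperbolic manifolds}
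\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider totally geodesic $k$-planes in a regular cover of a closed hyperbolic $n$-manifold, $n\geq 4$, with an arbitrary deck group. We show that if the critical exponent of the cover is larger than $n-k$, then every $k$-plane which is dense in the base is dense in the cover. This fails if the exponent is smaller than $n-k$. It follows that for $k>n/2$ the closure of every $k$-plane in every regular cover is a totally geodesic submanifold.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Consider a torsion-free cocompact lattice $\Gamma_0$ in $G=\SO^+(n,1)$ and a normal subgroup $\Gamma\lhd\Gamma_0$, so that $M=\Gamma\backslash\Hn$ is a regular cover of the closed manifold $M_0=\Gamma_0\backslash\Hn$. By a \emph{$k$-plane} we mean a complete totally geodesic subspace of $\Hn$ of dimension $k\geq2$. We study the closures of the images of $k$-planes in $M$.

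In $M_0$ these closures were determined by Ratner \cite{Ratner} and Shah \cite{Shah}. Call a plane \emph{periodic} if its stabilizer in $\Gamma_0$ acts cocompactly on it. By their theorem, the $\Gamma_0$-orbit of a $k$-plane is dense in the space of all $k$-planes unless the plane lies in a periodic plane of dimension less than $n$.

In infinite volume such rigidity depends on the manifold. McMullen, Mohammadi and Oh \cite{MMO1,MMO2} established it in the interior of the convex core of convex cocompact acylindrical $3$-manifolds, and showed that it fails for certain quasi-Fuchsian manifolds. In dimension $n\geq4$, Lee and Oh \cite{LeeOh} classified orbit closures for convex cocompact manifolds with Fuchsian ends; see \cite{Miller,Oh} for recent equidistribution results in that setting. These classifications rest on the frequent return of unipotent orbits to a compact set, which is deduced from the shape of the limit set.

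If $\Gamma$ is non-trivial and of infinite index, then $M$ is geometrically infinite and its limit set is the whole sphere. The limit set then gives no reason for a given plane to return to a compact set. Degenerate $3$-manifolds are considered in the preprint \cite{Mj}, and horocycle closures are known to be non-rigid already in $\mathbb Z$-covers of surfaces \cite{FLM}. One consequence of our main theorem is that planes of large dimension are rigid in all regular covers:

\begin{cor}\label{cor_large}
Let $n\geq4$ and $k>n/2$. Let $P$ be a $k$-plane, and let $\Pi$ be a periodic plane of least dimension containing $P$ (possibly $\Pi=\Hn$). Then one of the following holds:
\begin{enumerate}
\item $\Pi$ has trivial stabilizer in $\Gamma$, and $P$ is properly immersed in $M$.
\item The closure of the image of $P$ in $M$ is the image of $\Pi$, a properly immersed totally geodesic submanifold.
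\end{enumerate}
In particular, every hyperplane is closed or dense in $M$.
\end{cor}

Nothing is assumed here about the deck group or about the arithmeticity of $\Gamma_0$. For amenable deck groups, smaller planes are rigid too:

\begin{cor}\label{cor_amenable}
Let $n\geq4$ and $k\geq3$, and suppose $\Gamma_0/\Gamma$ is amenable. With $P$ and $\Pi$ as above, the closure of the image of $P$ in $M$ is the image of $\Pi$.
\end{cor}

Our proof does not use unipotent recurrence. We first find, at distance $O(R)$ along the plane, a region of $M$ in which its sheets are $e^{-cR}$-dense. We have no control over the location of this region. The main point is that the sheets can then be carried to any prescribed location at distance $O(R)$, in many short steps, with almost no loss of entropy at coarse scales. Indeed, the entropy deficit, viewed as a function of the scale, satisfies a discrete heat inequality, so it spreads diffusively while the sheets travel at linear speed.

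Finding the initial region requires a polynomial density theorem in $M_0$. For arithmetic lattices and hyperplanes such theorems are due to Lindenstrauss and Mohammadi \cite{LM} and to Lin \cite{Lin}; see \cite{LMY} for products of $\mathrm{SL}_2$, where intermediate subgroups occur. We prove the version we need, for all codimensions and all cocompact lattices. In doing so we follow the outline of \cite{LM}: a closing lemma, growth of dimension, and an argument of Venkatesh \cite{Venkatesh}.

\subsection{Statement of the Main Result}

Let $\cP_k$ be the space of $k$-planes in $\Hn$, and let $\delta(\Gamma)$ be the critical exponent of $\Gamma$.

\begin{thm}\label{main_theorem}
Let $n\geq4$ and $2\leq k<n$. Let $\Gamma$ be a normal subgroup of a torsion-free cocompact lattice $\Gamma_0<G$, with
\[ \delta(\Gamma)>n-k. \]
Then for every $P\in\cP_k$, the orbit $\Gamma P$ is dense in $\cP_k$ if and only if $\Gamma_0P$ is.
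\end{thm}

The threshold $n-k$ cannot be lowered (\S\ref{sec_sharp}). Theorem~\ref{thm_effective} is a version with a polynomial rate. We do not treat the case $\delta(\Gamma)=n-k$, nor bases with cusps. The assumption $n\geq4$ is used only in Lemma~\ref{lma_family}, where $G$ is required to be absolutely simple.

\subsection{Structure of the Paper}
Section~\ref{sec_entropy} contains two entropy inequalities. Polynomial density in $M_0$ is proved in \S\ref{sec_base}. In \S\ref{sec_steering} we use the hypothesis on $\delta(\Gamma)$ to construct well distributed elements in a given coset of $\Gamma$. Theorem~\ref{main_theorem} is proved in \S\ref{sec_proof}, and the corollaries in \S\ref{sec_consequences}.

\section{Entropy under Magnification}\label{sec_entropy}

\subsection{Notation}
We view $\Hn$ as a hyperboloid in $\R^{n,1}$, with base point $o$ and boundary the unit sphere $S\subset\R^n$. Put $v_\xi=(1,\xi)$ for $\xi\in S$. For $g\in G$ let $|g|=d(o,go)$, and let $\xi(g)\in S$ be the direction of $go$. Fix opposite points $\xi^\pm\in S$, and let $a_t$ be the translation by $t$ towards $\xi^+$ along the geodesic joining them. Let $K$ be the stabilizer of $o$, $K_0\cong\SO(n-1)$ the centralizer of $\{a_t\}$ in $K$, and $U^\pm$ the horospherical subgroup fixing $\xi^\pm$.

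The linear span of a plane $P$ is denoted $\widehat P$. We metrize $\cP_m$ by identifying $P$ with the matrix of the orthogonal projection onto $\widehat P$. Set
\[ b=1+\operatorname{diam}M_0,\qquad \Omega_m=\{P\in\cP_m: d(o,P)\leq b\}. \]
Spheres carry their uniform probability measure. Implied constants never depend on the large parameters $t,T,R$, on the level $j$, or on the density $\theta$ below. In a product of elements of $G$, $O(\eps)$ stands for an element within $O(\eps)$ of the identity.

We use two elementary facts repeatedly. First, let $P\in\Omega_m$ and $|g|=t+O(1)$, with $t$ large. Then $d(o,g^{-1}P)=O(1)$ if and only if $\dist(\xi(g),\partial P)\ll e^{-t}$, and $g^{-1}P\in\Omega_m$ if the last implied constant is small. Second, for every non-zero linear map $\varphi$ on $\widehat P$,
\begin{equation}\label{eq_remez}
\bigl|\{\xi\in\partial P:|\varphi(v_\xi)|\leq r\|\varphi\|\}\bigr|\ll r^{1/2}.
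\end{equation}

If $\gamma\in\Gamma_0$ and $\gamma o$ is within $O(1)$ of the ray $[o,\xi)$, we call $\gamma^{-1}\xi$ a \emph{zoom} of $\xi$ of length $|\gamma|$. In that case $\gamma^{-1}$ multiplies distances by a factor $\asymp e^{|\gamma|}$ on the ball of radius $O(e^{-|\gamma|})$ around $\xi$. A zoom of a zoom is a zoom, and the lengths add up to within $O(1)$.

Let $Z$ be a random variable with law $p$ on a finite set carrying weights $\varpi$ of total mass $O(1)$, and put $D(Z)=\E\log(p(Z)/\varpi(Z))$. Then $D(Z)\geq-O(1)$. For every set $B$ of values and every event $\mathcal A$,
\begin{equation}\label{eq_relent}
p(B)\log\frac1{\varpi(B)}\leq D(Z)+O(1),\qquad D(Z\mid\mathcal A)\leq\frac{D(Z)+O(1)}{\mathbb P(\mathcal A)}.
\end{equation}
The first bound follows from the log-sum inequality. The second holds because conditioning on a two-set partition lowers Shannon entropy by at most $\log2$.

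\subsection{The Averaging Inequality}
Fix $2\leq m<n$, and write $\Omega=\Omega_m$, $q=n-m$ and $N=q(m+1)=\dim\cP_m$. Let $t$ be a large multiple of $\log2$. For $j\geq1$ let $\cQ_j$ be the partition of $\Omega$ induced by the grid of cubes of side $\eps_0e^{-jt}$. Here $\eps_0$ is a small constant, whose value matters only in \S\ref{sec_proof}. We write $[x]_j$ for a vector $x$ rounded to precision $e^{-jt}$.

For each $Q\in\cQ_1$ fix $P_Q\in Q$. After applying a bounded element of $G$, we may assume that $\widehat P_Q=\R^{m,1}$, with orthogonal complement $\R^q$, and that $P_Q$ contains the axis of $a_t$. Every $P\in Q$ is then the graph of a linear map $w_P:\R^{m,1}\to\R^q$ of norm $O(e^{-t})$.

If $|\gamma|=t+O(1)$ and $d(\gamma o,P_Q)=O(1)$, then $\gamma=\kk a_tO(1)$ for a rotation $\kk$ of $P_Q$. Put $z_\gamma=\kk v_{\xi^+}$. Since $(\kk a_t)^{-1}P$ is the graph of $w_P\kk a_t$, for $P,P'\in Q$ and $w=w_P-w_{P'}$ we have
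\begin{equation}\label{eq_distortion}
\dist(\gamma^{-1}P,\gamma^{-1}P')\asymp\max\bigl\{e^t|w(z_\gamma)|,\ \|w|_{z_\gamma^\perp}\|,\ e^{-t}\|w\|\bigr\}.
\end{equation}

\begin{dfn}
Fix $\kappa\in(0,1]$. Let $\bp$ be a probability measure on elements of $\Gamma_0$ with $|\gamma|=t+O(1)$, and let $\nu$ be a finitely supported probability measure on $\Omega$. A \emph{step of density $\theta$} assigns sets $W_P\subseteq W_Q\subseteq\supp\bp$ to each $P\in\supp\nu$ and to its cell $Q\in\cQ_1$, so that:
\begin{enumerate}
\item $\bp(W_Q)\gg e^{-qt}$, and $d(\gamma o,P_Q)=O(1)$ for $\gamma\in W_Q$.
\item Under $\bp(\cdot\mid W_Q)$, the point $\xi(\gamma)$ falls in any given ball of radius $e^{-\kappa t}$ with probability $O(e^{-(m-1)\kappa t})$.
\item $\bp(W_P)\geq\theta\,\bp(W_Q)$, and $\gamma^{-1}P\in\Omega$ for $\gamma\in W_P$.
\end{enumerate}
\end{dfn}

Given a step, draw $P$ according to $\nu$ and then $\gamma$ according to $\bp(\cdot\mid W_P)$. Let $X_j,Y_j\in\cQ_j$ be the cells of $P$ and $\gamma^{-1}P$. Put $\cE=1+\log(1/\theta)$ and
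\begin{gather*}
H_j=H(X_j),\qquad V_j=H\bigl([w_P(z_\gamma)]_{j+1}\mid X_j,\gamma\bigr),\\
J_j=Njt-H(\gamma,Y_j)-\E\log\bigl(e^{qt}\bp(\gamma)\bigr).
\end{gather*}
For $Y\in\cQ_1$ let $I(Y)=e^{qt}\,\bp\{\gamma:\gamma Y\cap\Omega\neq\emptyset\}$. By the log-sum inequality,
\begin{equation}\label{eq_merge}
Njt-H(Y_j)\leq J_j+\E\log I(Y_1).
\end{equation}
This holds for any law of $(\gamma,P)$ with $P,\gamma^{-1}P\in\Omega$.

The next lemma is an entropy form of the subcritical estimates of B\'enard--He \cite{BH} and Lin \cite{Lin}.

\begin{lemma}\label{lma_average}
For every $j\geq2$,
\[ Njt-J_j\geq\frac{H_{j-1}+mH_j}{m+1}+V_j-O(\cE),\qquad V_j\geq\frac{H_{j+1}-H_j}{m+1}-O(\cE). \]
\end{lemma}

\begin{proof}
By \eqref{eq_distortion}, the pair $(\gamma,Y_j)$ determines $X_{j-1}$, $[w_P|_{z_\gamma^\perp}]_j$ and $[w_P(z_\gamma)]_{j+1}$ up to $O(1)$ choices. The first two of these are also determined, up to $O(1)$ choices, by $(\gamma,X_j)$. Hence
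\[ H(\gamma,Y_j)\geq H_{j-1}+H(\gamma\mid P)+H\bigl([w_P|_{z_\gamma^\perp}]_j\mid X_{j-1},\gamma\bigr)+V_j-O(1). \]
By (1) and (3), $H(\gamma\mid P)\geq-\E\log(e^{qt}\bp(\gamma))-O(\cE)$. It remains to bound the last two entropies.

Given $P$, draw further independent copies $\gamma_0,\dots,\gamma_m$ of $\gamma$, and write $z_i=z_{\gamma_i}$. By (3), the mutual information of $P$ and $(\gamma,\gamma_0,\dots,\gamma_m)$ given $X_1$ is $O(\cE)$. So conditioning on these elements lowers $H(X_{l+1}\mid X_l)$ by at most $O(\cE)$, for every $l\geq1$.

Let $\Delta$ be the least absolute value of a determinant of $m+1$ of the vectors $z_\gamma,z_0,\dots,z_m$, truncated to lie in $[e^{-t},1/2]$. By (2), (3) and \eqref{eq_remez}, each vector lies within $r$ of a given hyperplane with probability $O(\theta^{-1}r^{1/2})$, for $r\geq e^{-\kappa t}$. Therefore
\begin{equation}\label{eq_det}
\E\log(1/\Delta)\ll\cE .
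\end{equation}

Suppose $\Delta>e^{-t}$, and write $w_P=\sum_l\langle z_l,\cdot\rangle w_l$ with $w_l\in\R^q$. Then $[w_P|_{z_i^\perp}]_j$ determines $([w_l]_j)_{l\neq i}$ up to $\Delta^{-O(1)}$ choices, and all the $[w_l]_j$ together determine $X_j$ up to $O(1)$ choices. Shearer's inequality gives
\[ \sum_{i=0}^mH\bigl([w_P|_{z_i^\perp}]_j\mid X_{j-1},\gamma_i\bigr)\geq m(H_j-H_{j-1})-O(\cE). \]
The event $\Delta=e^{-t}$ is covered by the error term, since a cell of $\cQ_{j-1}$ contains $e^{O(t)}$ cells of $\cQ_j$. Similarly, the vectors $[w_P(z_i)]_{j+1}$ determine $X_{j+1}$ up to $\Delta^{-O(1)}$ choices, so $(m+1)V_j\geq H_{j+1}-H_j-O(\cE)$.
\end{proof}

\subsection{A Gain in the Absence of Lines}
Call a step \emph{uniform} if $\bp$ is the uniform measure on $\{\gamma\in\Gamma_0:||\gamma|-t|\leq b\}$ and $W_Q$ consists of all $\gamma\in\supp\bp$ with $\gamma^{-1}Q\cap\Omega\neq\emptyset$. Then $|W_Q|\asymp e^{(m-1)t}$, conditions (1) and (2) hold with $\kappa=1$, and $I(Y)\ll1$ for all $Y$.

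The following lemma is an elementary relative of Hochman's inverse theorem \cite{Hochman}.

\begin{lemma}\label{lma_gain}
Consider a uniform step, and let $j\geq2$, $\rho=e^{-(j+1)t}$ and $\eps_1,\eps_2\in(0,1)$. Assume that for all $X\in\cQ_j$, all $\gamma$ and all $\Lambda\in[e^{\eps_2t},e^t]$, the set
\[ \{w_P(z_\gamma):P\in X\cap\supp\nu,\ \gamma\in W_P\} \]
has at most $\Lambda^{1-\eps_1}$ points that are $\rho$-separated and lie within $\rho$ of one segment of length $\Lambda\rho$. Then
\[ V_j\geq\alpha(H_{j+1}-H_j)-O(\cE+\eps_2t),\qquad \alpha=\Bigl(m+\frac1{1+\eps_1/n}\Bigr)^{-1}>\frac1{m+1}. \]
The implied constant does not depend on $\eps_1,\eps_2$.
\end{lemma}

\begin{proof}
Keep the notation of the previous proof. Put $x_i=[w_P(z_i)]_{j+1}$, $x=(x_0,x_1)$, $y=[w_P(z_\gamma)]_{j+1}$ and
\[ \cF=(X_j,\gamma_0,\dots,\gamma_m,x_2,\dots,x_m),\qquad h=H(x\mid\cF,\gamma,y). \]
Revealing $x_2,\dots,x_m$, then $y$, and then $x$, we find
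\begin{equation}\label{eq_gain1}
H_{j+1}-H_j\leq mV_j+h+O(\cE).
\end{equation}
Let $P'$ be a conditionally independent copy of $P$ given $(\cF,\gamma,y)$, with corresponding $x'=(x_0',x_1')$. Put $\Lambda=\max(1,|x_1-x_1'|/\rho)\ll e^t$ and $\lambda=\E\log\Lambda$.

We shall count choices up to factors $\Delta^{-O(1)}$. By \eqref{eq_det}, these factors and the value of $\lceil\log(1/\Delta)\rceil$ cost entropy $O(\cE)$. The counts are trivial when $\Delta=e^{-t}$. Otherwise $z_\gamma=\sum c_iz_i$ with $\Delta\ll|c_i|\ll\Delta^{-1}$, and
\begin{equation}\label{eq_parallel}
c_0(x_0-x_0')+c_1(x_1-x_1')=O(\rho/\Delta).
\end{equation}

First, $(\cF,\gamma,x,x_1')$ leaves $\Delta^{-O(1)}$ choices for $x_0'$. Since $\sum_{p\in\mathbb Z^q}(1+|p|)^{-n}$ converges,
\begin{equation}\label{eq_gain2}
h=H(x'\mid\cF,\gamma,y,x)\leq H(x_1'\mid x_1)+O(\cE)\leq n\lambda+O(\cE).
\end{equation}

Second, suppose only $(\cF,x,x_1')$ is known. By \eqref{eq_parallel}, $x_0'$ lies within $\Delta^{-O(1)}\rho$ of a known segment of length $\Delta^{-O(1)}\Lambda\rho$. As $\gamma_0\in W_{P'}$, the hypothesis leaves at most $\Delta^{-O(1)}e^{\eps_2t}\Lambda^{1-\eps_1}$ choices for it.

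Third, $(\cF,x,x')$ determines $w_P-w_{P'}$ up to $O(\rho/\Delta)$. This map is $O(\rho)$ on $z_2$ and on $z_\gamma$, and has norm $\gg\Lambda\rho$ if $\Lambda>1$. So $z_2$ and $z_\gamma$ lie within $\Delta^{-O(1)}/\Lambda$ of a known hyperplane. Their directions are $\gg\Delta$ apart. Hence either $\Lambda\leq\Delta^{-O(1)}$, or the hyperplane cuts $\partial P_Q$ in a sphere of radius $\gg\Delta$. In both cases there are at most $\Delta^{-O(1)}\Lambda^{-1}e^{(m-1)t}$ choices for $\gamma$.

We now expand $H(\gamma,x'\mid\cF,x)$ in two ways. Revealing $\gamma$ first shows that it is at least $(m-1)t+h-O(\cE)$. Revealing $x_1'$, then $x_0'$, then $\gamma$ shows that it is at most
\[ V_j+(1-\eps_1)\lambda+(m-1)t-\lambda+O(\cE+\eps_2t). \]
Thus $h+\eps_1\lambda\leq V_j+O(\cE+\eps_2t)$. Together with \eqref{eq_gain1} and \eqref{eq_gain2} this proves the lemma.
\end{proof}

\section{Polynomial Density in the Base}\label{sec_base}

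\subsection{The Obstructions}
We first isolate the planes near which an orbit may be trapped. For non-arithmetic lattices this requires a spectral gap, which we deduce from the superrigidity theorem of Bader, Fisher, Miller and Stover \cite{BFMS}. A gap of this kind in dimension three is due to Solan \cite{Solan}.

\begin{lemma}\label{lma_family}
There are $A\geq1$, $\beta\in(0,1/2)$ and $\Gamma_0$-invariant families $\cT_1\subseteq\cT_2\subseteq\cdots$ of planes of dimension less than $n$ with the following properties.
\begin{enumerate}
\item Any unit ball meets $O(e^{AL})$ members of $\cT_L$.
\item Let $L$ be large, $2\leq m<n$, and $P\in\cP_m$ with $d(o,P)\leq b+1$. Suppose $\gamma^{-1}P$ is the same plane for at least $e^{(m-1-\beta)L}$ elements $\gamma\in\Gamma_0$ with $|\gamma|\leq L$. Then $P$ lies in a member of $\cT_L$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the situation of (2), fix one such element $\gamma_1$ and let $\Gamma'$ be generated by the elements $\gamma\gamma_1^{-1}$. It preserves $P$. Projecting $o$ and $\gamma_1o$ to any $\Gamma'$-invariant geodesic subspace, we find there $e^{(m-1-\beta)L}$ points of one orbit in a ball of radius $L$. These points are uniformly separated, so the subspace has dimension at least $m$. Thus $P$ is the unique minimal $\Gamma'$-invariant subspace, and the Zariski closure of $\Gamma'$ contains the copy $G_P$ of $\SO^+(m,1)$ acting on $P$.

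By \cite{Vinberg} and local rigidity, $\Ad\Gamma_0\subset\mathbf G(\ell)$ for an absolutely simple adjoint group $\mathbf G$ over the adjoint trace field $\ell$, which is a number field. The lattice is arithmetic if and only if it is bounded at all places of $\ell$ other than the given one; see \cite[\S2 and \S3.2]{BFMS}.

\medskip
\emph{The arithmetic case.} Let $\cT_L$ consist of the $\Gamma_0$-translates of the planes $P\neq\Hn$ with $d(o,P)\leq b+1$ that are minimal invariant subspaces of groups $\Gamma'<\Gamma_0$ generated by elements with $|\gamma|\leq2L$. Then (2) holds.

The linear span $\mathfrak A$ of $\Ad\Gamma'$ has a basis consisting of words of bounded length in the generators. Let $\mathbf v$ be the wedge product of this basis, and let $G$ act on it by conjugation. The group $\{g:\Ad g\in\mathfrak A\}$ contains $G_P$ and normalizes it. So $\mathbf v$ determines $P$, and $G_P$ fixes $\mathbf v$.

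If $\gamma P$ meets a fixed ball, then $\gamma\in O(1)G_P$, and so $\gamma\mathbf v$ has norm $e^{O(L)}$. Its coordinates lie in a fixed fractional ideal of $\ell$, and their other conjugates are bounded. This leaves $e^{O(L)}$ possibilities for $\gamma\mathbf v$, hence for $\gamma P$, and (1) follows.

\medskip
\emph{The non-arithmetic case.} By \cite[Theorem 1.1]{BFMS}, the maximal periodic planes of dimension less than $n$ form finitely many $\Gamma_0$-orbits. Let every $\cT_L$ be their union $\cT$. Let $\Gamma_P$ denote the stabilizer of $P$ in $\Gamma_0$.

We claim that the bottom of the spectrum of $\Gamma_P\backslash P$ is bounded away from $0$, uniformly over $m$-planes $P$ contained in no member of $\cT$. Given this, summation over balls of radius $L$ has norm $O(e^{(m-1-2\beta)L})$ on $L^2(\Gamma_P\backslash P)$, for some $\beta>0$. The injectivity radius is bounded below, so the same bound holds for the number of orbit points in a ball of radius $L$. This gives (2).

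Suppose the claim fails along a sequence $P_i$. Fix an $m$-plane $P_0$ and put $W=G_{P_0}$. Squares of functions with small Rayleigh quotient give probability measures $\mu_i$ on $\Gamma_{P_i}\backslash\{g:gP_0=P_i\}$ which are asymptotically $W$-invariant in total variation. We may assume their images in $\Gamma_0\backslash G$ converge to a $W$-invariant measure $\mu$.

We show that $\mu$ is Haar measure. Otherwise, by Ratner's measure classification \cite{RatnerMeasure}, it gives mass $c>0$ to the frames $g$ for which $gP_0$ lies in a member of $\cT$. Let $\pi_\Pi$ be the orthogonal projection onto $\widehat\Pi^\perp$. For $\mu_i$-almost every $g$ and every $\Pi\in\cT$, the form $B_{g,\Pi}(v)=\langle\pi_\Pi gv,\pi_\Pi gv\rangle$ on $\widehat P_0$ is non-zero and positive semidefinite. Consider the measures
\[ \int\sum_{\Pi\in\cT}\min\Bigl(1,\frac1T\log^+\frac1{\|B_{g,\Pi}\|}\Bigr)\,\delta_{[B_{g,\Pi}]}\,d\mu_i(g) \]
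on the projectivized cone of such forms. Their masses lie between $c-o(1)$ and $O(1)$, and each $h\in W$ moves them by $O_h(1/T)+o(1)$ in total variation. Letting $i\to\infty$ and then $T\to\infty$ gives a non-zero $W$-invariant measure. By Furstenberg's lemma \cite{Furstenberg} it is carried by fixed points. But $W$ preserves no non-zero semidefinite form. So $\mu$ is Haar measure.

Choose another place $v$ of $\ell$ at which $\Gamma_0$ is unbounded. By \cite[Theorem 1.6 and \S3]{BFMS}, for a faithful irreducible representation $V$ of $\mathbf G$ over $\ell_v$, no $W$-invariant measure on $\Gamma_0\backslash(G\times\mathbb P(V))$ projects to Haar measure.

However, the Zariski closure of $\Gamma_{P_i}$ in $\mathbf G$ is proper and of positive dimension. Its Lie algebra defines a $\Gamma_{P_i}$-invariant line in an exterior power of the adjoint representation, and this line is not $\mathbf G$-invariant. Along a subsequence, these lines project to lines $l_i$ in one non-trivial irreducible summand $V$, which is faithful since $\mathbf G$ is simple and adjoint. Push $\mu_i$ forward by $g\mapsto(g,l_i)$ and take a limit. The result is a $W$-invariant measure projecting to $\mu$, a contradiction.
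\end{proof}

Let $\varrho(P,\Pi)$ be the norm of $\pi_\Pi|_{\widehat P}$, with the Euclidean norm on the source and the Lorentzian norm on $\widehat\Pi^\perp$. It vanishes exactly when $P\subseteq\Pi$. If $P\in\Omega_k$ and $\varrho(P,\Pi)\leq1$, then $d(o,\Pi)=O(1)$. Applying $g$ to both planes changes $\varrho$ by a factor of at most $e^{|g|}$.

Fix a constant $A_0>A$, to be specified in \S\ref{sec_proof}. For an integer $R$, call $P\in\Omega_k$ \emph{$R$-generic} if $\varrho(P,\Pi)>e^{-A_0R}$ for all $\Pi\in\cT_R$. The other planes of $\Omega_k$ form a closed set of volume $O(e^{(A-A_0)R})$.

\begin{prop}\label{prop_base}
There are $C_1,c_1>0$ such that for large $R$ and every $R$-generic $P$, the set $\{\gamma P:\gamma\in\Gamma_0,\ |\gamma|\leq C_1R\}$ is $e^{-c_1R}$-dense in $\Omega_k$.
\end{prop}

The proof shows that zooms of $\partial P$ nearly fill spheres of larger and larger dimension. Put $A_1=2A+2$.

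\begin{dfn}
A set $F\subseteq S$ is \emph{$L$-avoiding} if $\dist(F,\partial\Pi)\geq e^{-A_1L}$ for all $\Pi\in\cT_L$ with $d(o,\Pi)\leq b+1$. It is \emph{$(m,T,\eps)$-filling} if, for some $P\in\Omega_m$, it contains $e^{(m-1-\eps)T}$ points that are $e^{-T}$-separated and lie within $e^{-T}$ of $\partial P$.
\end{dfn}

\begin{lemma}\label{lma_avoid}
Let $R$ be large and $P$ be $R$-generic. There is $F\subseteq\partial P$ of measure at least $1/2$ whose zooms of length in $[A_0R,R^2]$ form an $L$-avoiding set, for every integer $L\in[\sqrt R,R]$.
\end{lemma}

\begin{proof}
Fix $L$ and an integer $\tau\geq A_0R$. Suppose a zoom of $\xi\in\partial P$ of length $\tau+O(1)$ violates the condition. Then some $\Pi\in\cT_L$ passes within $O(1)$ of the point at distance $\tau$ on $[o,\xi)$, and $|\pi_\Pi v_\xi|\ll e^{-A_1L-\tau}$. Let $\tau_0=\lfloor d(o,\Pi)\rfloor\leq\tau+O(1)$.

There are $O(e^{AL})$ planes $\Pi$ with $\tau_0$ below a large constant. By genericity and \eqref{eq_remez}, each accounts for a set of $\xi$ of measure $O(e^{-A_1L/2})$.

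For larger $\tau_0$, cover $\partial P$ with bounded multiplicity by caps of radius e$^{-\tau_0}$. The ray $[o,\xi)$ is within $O(1)$ of $\Pi$ at time $\tau_0$, so $O(e^{AL})$ planes are relevant to each cap. Zoom into a cap by $\gamma$ of length $\tau_0+O(1)$. A bounded time earlier the ray is still far from $\Pi$, so $\varrho(\gamma^{-1}P,\gamma^{-1}\Pi)\gg1$. By \eqref{eq_remez}, $\Pi$ accounts for a proportion $O(e^{-(A_1L+\tau-\tau_0)/2})$ of the cap.

Summing over $\tau_0$ gives measure $O(e^{-L})$. The sum over $L$ and $\tau$ tends to $0$ as $R\to\infty$.
\end{proof}

\subsection{Raising the Dimension}

\begin{lemma}\label{lma_growth}
For $2\leq m<n$ and $\eps'\in(0,1)$ there is $\eps>0$ such that the following holds for large $T$. Let $F$ be $(m,T,\eps)$-filling, and $L$-avoiding for all integers $L\in[\eps T,T]$. Then the zooms of $F$ of length at most $T$ form an $(m+1,T',\eps')$-filling set, for some $T'\in[\eps T,T]$.
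\end{lemma}

\begin{proof}
We work with planes $P\in\Omega_m$ marked by sets $F_P\subseteq\partial P$ of measure $\gg\theta:=e^{-\eps T}$. The initial plane is the one filled by $F$, marked by the points within $2e^{-T}$ of $F$.

Given a marked plane and a large $t$, consider the $\gamma\in\Gamma_0$ with $||\gamma|-t|\leq b$ and $\gamma^{-1}P\in\Omega_m$. Balls $B_\gamma$ of radius $O(e^{-t})$ around the points $\xi(\gamma)$ cover $\partial P$ with bounded multiplicity. Hence $\gamma^{-1}(F_P\cap B_\gamma)$ has measure $\gg\theta$ for a set $W_P$ of $\gg\theta e^{(m-1)t}$ elements. We use it to mark $\gamma^{-1}P$; if a plane arises in several ways, we keep any one marking. This defines uniform steps of density $\gg\theta$. We shall make a bounded number of them, of total length at most $T/4$. Every marked point then lies within $e^{-T/2}$ of a zoom of $F$.

\medskip
\emph{Initial entropy.} Let $L=\lfloor cT\rfloor$, where $c<1/(2A_1)$ is chosen below. Make a first step, of length $L-b$, from the initial plane $P$. We claim that for a large constant $A_2$, no ball of radius $e^{-A_2L}$ contains $\gamma^{-1}P$ for $e^{(m-1-\beta)L}$ elements $\gamma\in W_P$.

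Suppose some ball does, and let $\gamma_1$ be one of these elements. The projection onto $\widehat P$ commutes with every $\gamma\gamma_1^{-1}$ up to an error $e^{O(L)-A_2L}$. By local rigidity, $\Gamma_0$ is conjugate to a group with entries in a number field. The elements $\gamma\gamma_1^{-1}$ have word length $O(L)$, so their common commutant is defined by a linear system of bounded size and logarithmic height $O(L)$. Its non-zero minors are at least $e^{-O(L)}$ in absolute value. Hence the commutant contains a matrix within $e^{O(L)-A_2L}$ of the projection.

The spectral subspace of this matrix for the eigenvalues near $1$ is invariant under all $\gamma\gamma_1^{-1}$. For $A_2$ large, it defines an $m$-plane within $e^{-2A_1L}$ of $P$. By Lemma~\ref{lma_family} this plane lies in a member of $\cT_L$, which is impossible as $F$ is $L$-avoiding.

If $\eps$ is small compared with $c$, the law of $\gamma^{-1}P$ therefore has entropy at least $\beta L/2$ at all scales finer than $e^{-A_2L}$.

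\medskip
\emph{Finding a line.} Make $s$ further steps of length $t=L/J+O(1)$, where $J$ and $s$ are constants. Suppose the hypothesis of Lemma~\ref{lma_gain}, with $\eps_1=\eps'/2$, holds at each of these steps for all $2\leq j\leq s+2$. By that lemma, Lemma~\ref{lma_average} and \eqref{eq_merge}, the entropies $H_j'$ after a step satisfy
\[ H_j'\geq\frac1{m+1}H_{j-1}+\Bigl(\frac m{m+1}-\alpha\Bigr)H_j+\alpha H_{j+1}-O(\eps T+\eps_2t). \]
The coefficients are the transition probabilities of a random walk on the integers with positive drift. Started at $2$, it tends to infinity without visiting $1$ with some probability $p=p(\eps')>0$. If $s$ is large in terms of $J$ and $\eps'$, then after $s$ steps
\[ H_2\geq p\beta L/4-s\cdot O(\eps T+\eps_2t). \]
On the other hand, $H_2\leq2Nt+O(1)$.

Choose $J>16N/(p\beta)$, then $s$, then $c$ so small that $L+(s+2)t<T/5$, then $\eps_2$, and finally $\eps$. The two bounds are then contradictory. So the hypothesis of Lemma~\ref{lma_gain} fails at some step, for some $j\leq s+2$, $X\in\cQ_j$, $\gamma$ and $\Lambda\in[e^{\eps_2t},e^t]$.

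\medskip
\emph{The larger sphere.} Put $r=e^{-jt}$. We have found $\gg\Lambda^{1-\eps'/2}$ planes $P_i\in X$ with $\gamma\in W_{P_i}$, whose images $P_i'=\gamma^{-1}P_i$ are graphs of bounded maps $\widetilde w_i=w_{P_i}\kk a_t$ satisfying
\[ \widetilde w_i=\widetilde w_1+c_i\,\varphi(\cdot)\,e+O(r). \]
Here $e\in\R^q$ is the direction of the segment, $\varphi$ is the coordinate along $v_{\xi^+}$, and the numbers $c_i=O(\Lambda r)$ are $r$-separated. Thus every $P_i'$ lies within $O(r)$ of being contained in the $(m+1)$-plane $P^*$ spanned by $P_1'$ and $e$.

Discard from the marking of each $P_i'$ the points where $|\varphi|$ is less than a small multiple of $\theta^2$. By \eqref{eq_remez}, the markings still have measure $\gg\theta$. Now an $r$-ball meets only $O(\theta^{-2})$ of them. Their union therefore contains $\gg\theta^3\Lambda^{1-\eps'/2}r^{-(m-1)}$ points that are $r$-separated.

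These points lie within $O(\Lambda r)$ of $\partial P_1'$. So some ball of radius $\Lambda r$ contains $\gg\theta^3\Lambda^{m-\eps'/2}$ of them. Each is within $O(r)$ of $\partial P^*$ and within $e^{-T/2}=o(r)$ of a zoom of $F$. Zoom into this ball, at a point of $\partial P_1'$, by an element of length $\log(1/\Lambda r)+O(1)$. For $\eps$ small enough, this proves the lemma with $T'=\log\Lambda-O(1)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_base}}
Identify $S\smallsetminus\{\xi^-\}$ with $\R^{n-1}$, and write $u_v\in U^-$ for translation by $v$. We use exponential mixing and its standard consequence for expanding horospheres \cite{KM}. There is $\kappa_0\in(0,1)$ such that, for $C^1$ functions on $\Gamma_0\backslash G$ with $f\geq0$, and for every $x$,
\begin{gather}
\Bigl|\int f_1(y)f_2(yg)\,dy-\int f_1\int f_2\Bigr|\ll e^{-\kappa_0|g|}\|f_1\|_{C^1}\|f_2\|_{C^1},\label{eq_mixing}\\
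\int_{[0,1]^{n-1}}f(xu_va_\tau)\,dv\ll\int f+e^{-\kappa_0\tau}\|f\|_{C^1}.\label{eq_horosphere}
\end{gather}

Let $1/\eps$ be a large integer. A suitable zoom of length $A_0R+O(1)$ of the set in Lemma~\ref{lma_avoid} has measure $\gg1$ in the boundary of a plane of $\Omega_k$. Apply Lemma~\ref{lma_growth} to it $n-k$ times, starting with $T=R$ and choosing the parameters in reverse order. We obtain an $(n,T,\eps)$-filling set with $T\asymp R$. Each of its points lies on the boundary of a plane $\gamma^{-1}P$ at bounded distance from $o$, with $|\gamma|=O(R)$.

After a rotation, a fixed proportion of these points lie in a bounded part of $\R^{n-1}$. Put $r=\eps T$. At the cost of a factor $e^{-O(r)}$, we may assume that the tangent spaces of the corresponding spheres at these points agree up to $e^{-r}$. Compare the covering numbers of the remaining set at the scales $e^{-ir}$, $1\leq i\leq1/\eps$. For some $i\geq1$, a cube of side $e^{-ir}$ contains $e^{(n-1-C\eps)r}$ points that are $e^{-(i+1)r}$-separated, where $C$ depends only on $n$.

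Once the cube is rescaled to unit size, the spheres have curvature $O(e^{-r})$. Fix a $k$-plane $P_0$ containing the axis of $a_t$. We have found $g\in G$ with $|g|=O(R)$, and $F\subseteq[0,1]^{n-1}$ of measure $\gg e^{-C\eps r}$, such that for each $v\in F$ one of our planes has the form $P_v=gu_vO(e^{-r})P_0$.

Let $g_*P_0\in\Omega_k$ be any target, with $g_*$ bounded. Let $\psi\geq0$ be a bump function of integral $1$ supported in the $e^{-s}$-ball around $\Gamma_0g_*$. Choose a unit vector $e$ in the linear space $\partial P_0\smallsetminus\{\xi^-\}$, put $l=e^{\kappa_0r/8}$, and set
\[ f(y)=\Bigl(\frac1l\int_0^l\psi(yu_{xe})\,dx-1\Bigr)^2. \]
Then $\|f\|_{C^1}\ll e^{O(s)}l^2$, and $\int f\ll e^{O(s)}l^{-\kappa_0}$ by \eqref{eq_mixing}. Take $s$ to be a small multiple of $r$. By \eqref{eq_horosphere},
\[ \int_{[0,1]^{n-1}} f(\Gamma_0gu_va_{r/2})\,dv\ll e^{-c'r}, \]
where $c'>0$ does not depend on $\eps$.

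If $C\eps<c'$, the integrand is less than $1$ at some $v\in F$. So $\gamma gu_va_{r/2}u_{xe}=g_*O(e^{-s})$ for some $x\in[0,l]$ and $\gamma\in\Gamma_0$, and necessarily $|\gamma|=O(R)$. The element $a_{r/2}u_{xe}$ preserves $P_0$, and conjugation by it has norm $O(e^{r/2}l^2)$. Hence $\gamma P_v$ is within $O(e^{-s}+e^{-r/4})$ of $g_*P_0$. \qed

\section{Steering Measures}\label{sec_steering}

From now on $\Omega=\Omega_k$, $q=n-k$, $N=\dim\cP_k$, and $\delta(\Gamma)>q$.

\subsection{Construction}
The following lemma is a two-sided variant of the construction of Bishop and Jones \cite{BJ}.

\begin{lemma}\label{lma_steer}
There are $\eta,\sigma>0$ such that the following holds for large $t$ and all $g\in\Gamma_0$ with $|g|\leq\eta t$. There is a probability measure $\bp$ on elements $\gamma\in\Gamma g$ with $|\gamma|=t+O(1)$, for which the laws $\mu^\pm$ of $\xi(\gamma^{\pm1})$ satisfy:
\begin{enumerate}
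\item $\mu^\pm(B)\ll r^{q+\sigma}$ for every ball $B$ of radius $r\geq e^{-t}$.
\item The Wasserstein distance from $\mu^\pm$ to $\Leb$ is $O(e^{-\eta t})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix disjoint closed balls $B^\pm\subset S$ and a large constant $C$. Call $x\in G$ \emph{admissible} if $|x|\geq C$ and $\xi(x^{\pm1})\in B^\pm$. For a product of admissible letters, the vertices $x_0\cdots x_io$ lie in order within $O(1)$ of the geodesic from $o$ to the last vertex. This remains true if the first letter satisfies only the condition on $\xi(x^{-1})$, and the last only the condition on $\xi(x)$.

Since $\Gamma$ acts minimally on $S$, any long element can be made admissible by multiplying it on both sides by bounded elements of $\Gamma$. Hence a coset $\Gamma x$ contains admissible elements of every length greater than $|x|$, up to $O(1)$.

Choose $s\in(q,\delta(\Gamma))$, and then a small $\eta$ with $\sigma:=s(1-19\eta)-q>0$. There are arbitrarily large $L$, and sets $\Sigma\subset\Gamma$ of admissible elements with lengths in $[L-O(1),L]$, for which $|\Sigma|e^{-sL}$ is arbitrarily large. Fix such a pair.

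Put $\tau=\eta t$ and $p=\lfloor(1-6\eta)t/2L\rfloor$. Take two independent uniform points on the sphere of radius $\tau$ around $o$, and $h,h'\in\Gamma_0$ with $ho,h'o$ within $b$ of them. Multiplying $h,h'$ on the right by bounded elements of $\Gamma$, arrange that $\xi(h^{-1})\in B^-$ and $\xi(h'^{-1})\in B^+$. Let $x_1,\dots,x_{2p}$ be independent and uniform in $\Sigma$, and set
\[ \gamma=h\,x_1\cdots x_p\;y\;x_{p+1}\cdots x_{2p}\,h'^{-1}. \]
Here $y\in\Gamma h^{-1}gh'$ is admissible, with length chosen so that $|\gamma|=t+O(1)$. For $L$ large the required length lies between $4\eta t-O(1)$ and $5\eta t$, so $y$ exists. As $\Gamma$ is normal, $\gamma\in\Gamma g$. Let $\bp$ be the law of $\gamma$.

By symmetry it suffices to treat $\mu^+$. The point $\xi(\gamma)$ is within $O(e^{-\tau})$ of a uniform point. This gives (2), and also (1) for $r\gg e^{-\tau}$.

Now let $B$ have radius $e^{-l}$, with $\tau\leq l\leq t$. If $\xi(\gamma)\in B$, the vertices at distance at most $l$ from $o$ lie within $O(1)$ of a fixed ray. This leaves $O(1)$ choices for $h$ and $O(t)$ choices for $y$. It also leaves a number of choices for each successive $x_i$ that is bounded independently of $L$. If $j$ of the letters $x_i$ are completed within distance $l$, then
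\[ \mu^+(B)\ll e^{-(n-1)\tau}e^{-sLj}, \]
with an additional factor $t$ when $j>p$. For $l\leq t/3$ we may take $j\leq p$ with $jL=l-\tau-O(1)$. For $l\geq t/3$ we may take $jL=l-6\eta t-O(1)$. Both cases give (1).
\end{proof}

For $P\in\Omega$ write $\partial P=S\cap A_P$, where $A_P$ is an affine $k$-plane in $\R^n$. For a signed measure $\mu$ on $S$ put
\[ \mathcal R_\rho\mu(P)=\rho^{-q}\mu\{\xi:\dist(\xi,A_P)\leq\rho\}. \]
On $\Omega$ we have $\dist(\xi,A_P)\asymp\dist(\xi,\partial P)$ and $\mathcal R_\rho\Leb\asymp1$. The next estimate is the usual energy argument for slices \cite{Mattila}.

\begin{lemma}\label{lma_L2}
There is $\kappa_1>0$ with the following property. Let $\rho\ll e^{-t}$. Let $\mu$ be a probability measure within Wasserstein distance $O(e^{-\eta t})$ of $\Leb$, giving mass $O(r^{q+\sigma/2})$ to balls of radius $r\geq\rho$. Then for every Lipschitz function $\chi$,
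\[ \int_\Omega|\mathcal R_\rho(\chi\mu)-\mathcal R_\rho(\chi\Leb)|^2\ll\|\chi\|_{\mathrm{Lip}}^2\,e^{-\kappa_1t}, \]
where the Lipschitz norm includes the supremum norm.
\end{lemma}

\begin{proof}
Integrate instead over all affine $k$-planes, with the motion-invariant measure. The result is $\iint\Phi(|\xi-\xi'|)\,d\lambda\,d\lambda$, where $\lambda=\chi(\mu-\Leb)$. Here $\Phi(d)$ is the average of $\rho^{-2q}1_{B_\rho}*1_{B_\rho}$ over projections of a vector of length $d$ to a random $q$-dimensional subspace.

That projection has density proportional to $d^{-q}(1-|y|^2/d^2)^{(k-2)/2}$. So $\Phi(d)\ll\max(d,\rho)^{-q}$, and $|\Phi'(d)|\ll d^{-q-1}$ for $d\geq4\rho$.

Let $r\geq4\rho$. By the Wasserstein bound, the kernel $\Phi(\max(d,r))$ contributes $O(\|\chi\|^2_{\mathrm{Lip}}r^{-q-1}e^{-\eta t})$. By dyadic summation, the remainder contributes $O(\|\chi\|^2_\infty r^{\sigma/2})$. Take $r=e^{-\eta t/(q+2)}$.
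\end{proof}

\subsection{Typical Planes}
Given a small $\eps$, say that $\gamma$ has \emph{type} $(\kk,\kk')\in K^2$ if
\[ \gamma=O(\eps)\,\kk a_l\kk'\,O(\eps),\qquad\log(1/\eps)\leq l\ll\log(1/\eps). \]

\begin{lemma}\label{lma_types}
Every type is realized by an element of $\Gamma$, with uniform implied constants.
\end{lemma}

\begin{proof}
For $\Gamma_0$ this follows from \eqref{eq_mixing}, applied to bump functions. The normalizer of $\{a_t\}$ in $K$ is a copy of $\mathrm O(n-1)$; let $K_1$ be its non-identity component.

Fix $\gamma_0\in\Gamma\smallsetminus\{e\}$, and $\kk_0\in K$ such that $x=\kk_0^{-1}\xi^-$ is not fixed by $\gamma_0$. The Bruhat decomposition gives $\kk_0\gamma_0\kk_0^{-1}\in U^-\{a_t\}\,\omega\, U^-$ with $\omega\in K_1$. In coordinates in which $\gamma_0$ is a similarity with rotational part $O$, the element $\omega$ is conjugate to the product of $O$ and the reflection in the direction $\gamma_0x-x$. We may therefore choose $\kk_0$ so that $\omega$ is not central.

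The conjugacy class $\mathcal C$ of $\omega$ is connected, symmetric and not a point. Hence $\mathcal C^2$ generates a non-trivial connected normal subgroup of $\mathrm O(n-1)$, which must be $K_0$. By Baire's theorem and compactness, $\mathcal C^{p}=K_0$ for some even $p\geq4$.

If $h\in\Gamma_0$ has type $(\kk,\kk_0)$, then $h\gamma_0h^{-1}\in\Gamma$ has type $(\kk,\omega\kk^{-1})$, because conjugation by $a_l$ contracts $U^-$. Varying $\kk$ in its coset $\kk K_0$, we may replace $\omega$ by any element of $\mathcal C$.

Given $(\kk,\kk')$, choose $\kk_1=\kk,\kk_2,\dots,\kk_p$ with $\kk_p\xi^+=\kk'^{-1}\xi^-$, such that consecutive points $\kk_i\xi^+$ are $\gg1$ apart. Then $\kk_i^{-1}\kk_{i+1}\in U^+c_i\{a_t\}U^+$, with $c_i\in K_1$ and bounded factors. A product of elements of types $(\kk_i,\omega_i\kk_i^{-1})$ has type
\[ (\kk,\ \omega_1c_1\omega_2\cdots c_{p-1}\omega_p\,\kk_p^{-1}). \]
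As the $\omega_i$ range over $\mathcal C$, the product $\omega_1c_1\cdots\omega_p$ ranges over $K_1$, which contains $\kk'\kk_p$.
\end{proof}

\begin{prop}\label{prop_typical}
There is $\kappa_2\in(0,1)$ such that the following holds for large $T$. There is a set $E_T\subset\Omega$, covered by $e^{(N-\kappa_2)T}$ balls of radius $e^{-T}$, such that for $P\in\Omega\smallsetminus E_T$ the set $\{\gamma P:\gamma\in\Gamma,\ |\gamma|\leq T\}$ is $e^{-\kappa_2T}$-dense in $\Omega$.
\end{prop}

\begin{proof}
Put $t=T/5$ and $\eps=e^{-ct}$, with $c$ small. Let $\bp$ be given by Lemma~\ref{lma_steer} for $g=e$. Fix $P_*,P'$ in an $\eps$-net of $\Omega$, and a $k$-plane $P_0$ containing the axis of $a_t$. Write $\kk'P'=u^-P_0$, with $\kk'\in K$ and $u^-\in U^-$ bounded.

For $\gamma\in\supp\bp$ write $\gamma=\kk a_{|\gamma|}\kk''$. Whenever $\xi(\gamma)$ is within $O(\eps)$ of $\partial P_*$, use the freedom to move an element of $K_0$ between $\kk$ and $\kk''$ to arrange that $\kk^{-1}P_*=O(\eps)u^+P_0$, with $u^+\in U^+$ bounded. Multiply $\gamma$ on the right by an element of $\Gamma$ of type $(\kk''^{-1},\kk')$. This gives
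\[ \widetilde\gamma=\kk g_1a_l\kk'O(\eps)\in\Gamma,\qquad g_1=O(e^{-t}),\quad t\leq l\leq t+O(ct). \]
The point $\zeta(\gamma)=\kk g_1a_lu^-\xi^+$ is within $O(e^{-t})$ of $\xi(\gamma)$.

Choose $\rho=e^{-t-O(ct)}$ so that always $\rho e^l\leq\eps$. For $c$ small, the law of $\zeta(\gamma)$ satisfies the hypotheses of Lemma~\ref{lma_L2}. So for all $P\in\Omega$ outside a set of volume $O(e^{-\kappa_1t})$, the sphere $\partial P$ passes within $O(\rho)$ of some $\zeta(\gamma)$.

Suppose that such a $P$ is also within $\eps$ of $P_*$. The plane
\[ P_1=(\kk g_1a_lu^-a_{-l})^{-1}P \]
is $O(\eps)$-close to $u^+P_0$, and its boundary passes within $O(\rho)$ of $\xi^+$. Thus $P_1=O(\rho)\,\kk_1u_1P_0$, with $\kk_1=O(\eps)$ in $K_0$ and $u_1\in U^+$ bounded. It follows that $a_{-l}P_1$ is $O(\eps)$-close to $P_0$. Hence $\widetilde\gamma^{-1}P=O(\eps)\kk'^{-1}u^-a_{-l}P_1$ is $O(\eps)$-close to $P'$.

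There are $O(\eps^{-2N})$ pairs $P_*,P'$. So for $c$ small, and for $P$ outside a set $E$ of volume $e^{-\kappa_1t/2}$, the set $\{\gamma P:\gamma\in\Gamma,\ |\gamma|\leq2t\}$ is $O(\eps)$-dense in $\Omega$. This persists when $P$ is moved by $e^{-5t}$. Let $E_T$ consist of the planes whose $e^{-T}$-neighborhood in $\Omega$ lies in $E$. Comparing volumes bounds its covering number as required.
\end{proof}

\section{Proof of Theorem~\ref{main_theorem}}\label{sec_proof}

For a probability measure $\nu$ on $\Omega$, define the \emph{deficit}
\[ D_j(\nu)=Njt-H(\nu,\cQ_j)+C_0, \]
where the constant $C_0$ is chosen so that always $D_j\geq1$. Note that $D_j\leq D_{j+1}+O(1)$. To keep away from $\cT_R$ we use a Margulis function, as in \cite{EM}:
\[ f_R(P)=\sum_{\Pi\in\cT_R,\ \varrho(P,\Pi)\leq1}\varrho(P,\Pi)^{-s}. \]

\begin{lemma}\label{lma_transport}
There are $s\in(0,1)$ and $C$ such that the following holds for large $t\leq R$. Let $g\in\Gamma_0$ with $|g|\leq\eta t$, and let $\nu$ be a finitely supported probability measure on $\Omega$ with $D_3(\nu)\leq t/C$. Then there is a probability measure $\nu'$ on
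\[ \Omega\cap\{\gamma^{-1}P:P\in\supp\nu,\ \gamma\in\Gamma g,\ |\gamma|\leq2t\} \]
such that, for all $j\geq2$,
\begin{align}
D_j(\nu')&\leq\Bigl(1+\frac{CD_3(\nu)}t\Bigr)\frac{D_{j-1}(\nu)+(k-1)D_j(\nu)+D_{j+1}(\nu)}{k+1}+C,\label{eq_heat}\\
\nu'(f_R)&\leq e^{-st/4}\,\nu(f_R)+e^{(A+1)R}.\label{eq_margulis}
\end{align}
\end{lemma}

\begin{proof}
Let $\bp$ be given by Lemma~\ref{lma_steer}. Let $\rho=\eps_0e^{-t}$, and let $\kappa\leq\min(\kappa_1,1/2)$ be small. Take a partition of unity $\{\chi\}$ on $S$ at scale $e^{-\kappa t}$. By Lemma~\ref{lma_L2} and Chebyshev's inequality, all $P^*\in\Omega$ outside a set of volume $O(e^{-\kappa t})$ satisfy
\[ \mathcal R_\rho\mu^+(P^*)\gg1,\qquad\mathcal R_\rho(\chi\mu^+)(P^*)\ll e^{-(k-1)\kappa t}\quad\text{for all }\chi. \]
Call $Q\in\cQ_1$ \emph{good} if such a plane $P^*$ lies within $\rho$ of it. For $P\in Q$ then put
\[ W_P=W_Q=\{\gamma\in\supp\bp:\dist(\xi(\gamma),A_{P^*})\leq\rho\}. \]
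If $\eps_0$ is small, then $\gamma^{-1}P\in\Omega$ for all $\gamma\in W_P$. So this is a step of density $1$ on the good cells.

There are $O(e^{(N-\kappa)t})$ other cells, and by \eqref{eq_relent} their total $\nu$-mass is $O(D_3(\nu)/t)$. Condition $\nu$ on the good cells and make the step. By \eqref{eq_relent} and Lemma~\ref{lma_average}, $J_j$ is bounded by the right-hand side of \eqref{eq_heat}, for some $C$. In particular $J_2\leq O(D_3(\nu))$.

Next we discard the cells into which too many branches merge. For $Y\in\cQ_1$ and every $P\in\Omega$ within $e^{-t}$ of $Y$, we have $I(Y)\ll\mathcal R_{\rho'}\mu^-(P)$, where $\rho'\asymp e^{-t}$. Call $Y$ \emph{heavy} if $I(Y)$ exceeds a large constant. Lemma~\ref{lma_L2} gives
\[ \sum_{Y\text{ heavy}}I(Y)\,e^{-Nt}\ll e^{-\kappa t}. \]
Now $J_j=D(\gamma,Y_j)$ for the weights $e^{qt}\bp(\gamma)e^{-Njt}$ on the pairs with $\gamma Y_1\cap\Omega\neq\emptyset$. These weights have total mass $O(1)$, and the pairs with $Y_1$ heavy have mass $O(e^{-\kappa t})$.

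By \eqref{eq_relent} with $j=2$, the cell $Y_1$ is heavy with probability $O(D_3(\nu)/t)$. Let $\nu'$ be the law of $\gamma^{-1}P$ conditioned on the complementary event. Then \eqref{eq_relent} and \eqref{eq_merge} give \eqref{eq_heat}.

For \eqref{eq_margulis}, fix $P$ in a good cell and $\Pi\in\cT_R$. Write $\varrho=\varrho(P,\Pi)$ and $\varrho'=\varrho(\gamma^{-1}P,\gamma^{-1}\Pi)$. Always $\varrho'\gg e^{-t}\varrho$. If $\xi\in\partial P$ is nearest to $\xi(\gamma)$, then $|\gamma^{-1}v_\xi|\ll e^{-t}$, and so $\varrho'\gg e^t|\pi_\Pi v_\xi|$. By \eqref{eq_remez} and property (2) of a step, $\varrho'\gg e^{(1-\kappa)t}\varrho$ outside an event of probability $O(e^{-\kappa t/2})$. With $s=\kappa/4$ we get
\[ \E\,\varrho'^{-s}\ll e^{-st/2}\varrho^{-s}. \]
For each $\gamma$, the planes with $\varrho'\leq1<\varrho$ contribute $O(e^{AR+st})$ in total. The two conditionings multiply expectations by a bounded factor, and \eqref{eq_margulis} follows.
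\end{proof}

The exponent $s$ does not depend on the constant $A_0$ in the definition of genericity. We now fix $A_0=(A+3)/s$.

\begin{thm}\label{thm_effective}
There are $C_2,c_2>0$ such that the following holds for large $R$. Let $P$ be $R$-generic, and let $g_0\in\Gamma_0$ with $|g_0|\leq R$. Then the set
\[ \{\gamma g_0P:\gamma\in\Gamma,\ |\gamma|\leq C_2R\} \]
is $e^{-c_2R}$-dense in $\Omega$ and contains an $R$-generic plane.
\end{thm}

\begin{proof}
We may assume $c_1<1$. Put $T=c_1R$. By Proposition~\ref{prop_base} there is $g\in\Gamma_0$ with $|g|\leq C_1R$ and $gP\in\Omega\smallsetminus E_T$. By Proposition~\ref{prop_typical}, the set $\{\gamma gP:\gamma\in\Gamma,\ |\gamma|\leq T\}$ is $e^{-\kappa_2T}$-dense in $\Omega$.

Let $j_0$ be a large integer, and let $t$ be the largest multiple of $\log2$ with $j_0t\leq\kappa_2T$. Let $\nu_0$ be the uniform measure on $\asymp e^{Nj_0t}$ points of this set that are $e^{-j_0t}$-separated and lie in $\Omega$. Then
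\[ D_j(\nu_0)\leq N(j-j_0)^+\,t+O(1),\qquad\nu_0(f_R)\leq e^{C'R}, \]
where $C'$ does not depend on $j_0$. The second bound holds because $P$ is generic and has been moved by elements of length $O(R)$.

Choose an integer $B$, independent of $j_0$, so large that $l=Bj_0$ satisfies
\[ slt/4\geq C'R,\qquad\eta lt\geq2(C_1+1)R. \]
Subdividing a geodesic, write $gg_0^{-1}=g_1\cdots g_l$ with $g_i\in\Gamma_0$ and $|g_i|\leq\eta t$. Apply Lemma~\ref{lma_transport} with $g_1,\dots,g_l$ in turn, to obtain measures $\nu_1,\dots,\nu_l$.

To see that the lemma remains applicable, put $\lambda=1/(2B)$ and
\[ \phi(j)=\cosh\bigl(\lambda(j-\tfrac32)\bigr),\qquad\alpha_i=\frac{3N}\lambda\,e^{-\lambda(j_0-3/2)+\lambda^2i}. \]
We claim that, for large $t$,
\begin{equation}\label{eq_barrier}
D_j(\nu_i)\leq\alpha_i\,\phi(j)\,t\qquad(j\geq1,\ 0\leq i\leq l).
\end{equation}
Since $\lambda^2l=\lambda j_0/2$, we have $\alpha_l\to0$ as $j_0\to\infty$. Fix $j_0$ so large that $C\alpha_l\phi(3)\leq\lambda^2/4$ and $\alpha_l\phi(1)\leq\kappa_2/4$.

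For $i=0$, the claim follows from $x\leq e^{\lambda x}/\lambda$. Assume it holds for $i$. Then the hypothesis of Lemma~\ref{lma_transport} holds, and the first factor in \eqref{eq_heat} is at most $e^{\lambda^2/4}$. The averaging in \eqref{eq_heat} multiplies $\phi$ by at most $\cosh\lambda\leq e^{\lambda^2/2}$. So for $j\geq2$,
\[ D_j(\nu_{i+1})\leq e^{3\lambda^2/4}\alpha_i\phi(j)t+O(1). \]
The same holds for $j=1$, because $D_1\leq D_2+O(1)$ and $\phi(1)=\phi(2)$. For large $t$ this proves \eqref{eq_barrier}.

As $\Gamma$ is normal, $\nu_l$ is supported on planes $\gamma g_0P$ with $\gamma\in\Gamma$ and $|\gamma|=O(R)$. Since $D_1(\nu_l)\leq\kappa_2t/4$, its support meets $\gg e^{(N-\kappa_2/4)t}$ cells of $\cQ_1$, and so is not contained in $E_t$. Proposition~\ref{prop_typical} now gives the asserted density, as $t\asymp R$.

Finally, iterating \eqref{eq_margulis} gives $\nu_l(f_R)\leq e^{(A+2)R}$. A plane that is not $R$-generic has $f_R\geq e^{(A+3)R}$. So the support of $\nu_l$ contains an $R$-generic plane.
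\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_theorem}]
Assume $\Gamma_0P$ is dense, and let $R$ be large. The $R$-generic planes contain a non-empty open set, so $\Gamma gP$ contains one of them for some $g\in\Gamma_0$. The elements with $|g_0|\leq R$ generate $\Gamma_0$. By repeated use of Theorem~\ref{thm_effective}, for every $g\in\Gamma_0$ the orbit $\Gamma gP$ contains an $R$-generic plane and is $e^{-c_2R}$-dense in $\Omega$.

Letting $R\to\infty$, we find that the closure of $\Gamma gP=g\Gamma P$ contains $\Omega$, for every $g\in\Gamma_0$. Hence the closure of $\Gamma P$ contains $\Gamma_0\Omega=\cP_k$. The converse implication is trivial.
\end{proof}

\section{Consequences of the Main Theorem}\label{sec_consequences}

\subsection{Closures of Planes}

\begin{proof}[Proof of Corollaries~\ref{cor_large} and~\ref{cor_amenable}]
Since $\Pi$ is periodic, its quotient by its stabilizer in $\Gamma$ is properly immersed in $M$. This settles the case $\Pi=P$. It also gives alternative (1) of Corollary~\ref{cor_large} when that stabilizer is trivial.

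Otherwise $m=\dim\Pi>k\geq3$. Let $\Gamma_0'$ be the subgroup of $\Gamma_0$ preserving $\Pi$ and its orientation, and put $\Gamma'=\Gamma\cap\Gamma_0'$. Being torsion-free, $\Gamma_0'$ acts faithfully on $\Pi$, as a cocompact lattice in $\SO^+(m,1)$. By the minimality of $\Pi$ and the theorem of Ratner and Shah, $\Gamma_0'P$ is dense among the $k$-planes of $\Pi$. By Theorem~\ref{main_theorem}, it suffices to show that $\delta(\Gamma')>m-k$.

In Corollary~\ref{cor_large}, $\Gamma'$ is a non-trivial normal subgroup of a lattice. A theorem of Roblin \cite{Roblin} and Jaerisch \cite{Jaerisch} gives the strict inequality $\delta(\Gamma')>(m-1)/2$. Since $2k\geq m+1$, we have $(m-1)/2\geq m-k$.

In Corollary~\ref{cor_amenable}, the quotient $\Gamma_0'/\Gamma'$ is amenable. So $\Gamma'$ is non-trivial, and $\delta(\Gamma')=m-1>m-k$ by Brooks' theorem \cite{Brooks}.
\end{proof}

\subsection{Sharpness of the Threshold}\label{sec_sharp}

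\begin{prop}
If $\delta(\Gamma)<n-k$, then for almost every $P\in\cP_k$ the orbit $\Gamma_0P$ is dense, while $\Gamma P$ is closed and discrete.
\end{prop}

\begin{proof}
There are countably many periodic planes, so $\Gamma_0P$ is dense for almost every $P$. Let $\Omega'\subset\cP_k$ be compact. If both $P$ and $\gamma^{-1}P$ lie in $\Omega'$, then $\partial P$ passes within $O(e^{-|\gamma|})$ of $\xi(\gamma)$. Such planes form a set of volume $O(e^{-(n-k)|\gamma|})$. These volumes are summable over $\Gamma$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
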